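\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\bz}{\bar{z}}
\newcommand{\hc}{\hat{c}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tQ}{\widetilde{Q}}
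\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Real mirror symmetry for toric Calabi-Yau 3-folds]{All-Genus Mirror Symmetry for Real Lagrangians in Toric Calabi-Yau 3-Folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror theorem in all genera for the open and unoriented Gromov-Witten invariants of the real locus of a toric Calabi-Yau 3-fold, defined by the localization rule of Walcher and Krefl-Walcher. The invariants are computed by topological recursion on the mirror curve, with a kernel twisted by an involution. We deduce Walcher's extended holomorphic anomaly equation for these 3-folds, which include the five local toric Fano surfaces. For $K_{\bP^2}$ we also prove the conifold gap conjectured by Krefl and Walcher.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Open and real Gromov-Witten invariants}
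Holomorphic curves with boundary in a Calabi-Yau 3-fold $X$ have been counted mainly for two kinds of Lagrangians. The first kind consists of the Aganagic-Vafa branes in a toric $X$. The second consists of real loci, that is, fixed sets of antiholomorphic involutions. Real loci also exist in compact 3-folds, and they are the main testing ground for open mirror symmetry beyond toric branes. Our basic example is the real locus of $K_{\bP^2}$, a line bundle over $\bR\bP^2$.

Walcher \cite{W3} observed that for a real locus, bordered and unorientable surfaces must be counted together. Equivalently, one counts closed curves preserved by the involution. Georgieva and Zinger \cite{GZ1} constructed such counts in all genera for compact real-orientable targets. The counts form a series
\[
G=\sum_{\chi\geq -2}\hbar^{\chi}G_\chi(Q),
\]
where $-\chi$ is the Euler characteristic of the quotient surface. Thus $G_{-1}$ counts disks and projective planes, and $G_0$ counts annuli, M\"obius strips, Klein bottles and tori.

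\subsection{Localization and large $N$ duality: conjectures and results}
The large $N$ duality for orthogonal and symplectic groups \cite{SV} predicts $G$ for the resolved conifold. Localization rules for other toric 3-folds were developed in \cite{DFM,BFM,W3,KW1}, and a real topological vertex in \cite{KW1,KPW}. Georgieva and Zinger confirmed Walcher's localization data for projective spaces \cite{GZ2}, and Georgieva and Ionel solved the real theory of local curves \cite{GI}. These methods compute one degree at a time. They say nothing about $G_\chi$ as a function on the moduli space.

\subsection{Mirror symmetry: conjectures and results}
For Aganagic-Vafa branes, mirror symmetry is now understood in all genera. Fang and Liu \cite{FL} proved the disk conjecture of \cite{AV,AKV}. The remodeling conjecture \cite{BKMP} was proved by Eynard-Orantin \cite{EO2} and Fang-Liu-Zong \cite{FLZ}; see \cite{FLYZ} for several branes. For closed invariants the holomorphic anomaly equation is also known \cite{EMO,LP,CI}, and so is the conifold gap \cite{Br,FCCZ}.

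For real loci there are two predictions in higher genus.
\begin{enumerate}
\item[M1.] (Walcher \cite{W2,W3}.) Each $G_\chi$ is the holomorphic limit of a function defined globally on the mirror moduli space. These functions satisfy an \emph{extended holomorphic anomaly equation}, whose new term is the infinitesimal invariant of a normal function.
\item[M2.] (Krefl-Walcher \cite{KW1,KW2}.) For $K_{\bP^2}$, the expansion of $G_\chi$ at the conifold point has a gap. The leading coefficients differ from those of the closed theory.
\end{enumerate}
Both were tested numerically for $K_{\bP^2}$ in \cite{KW1}, and the solutions of the equation in M1 were described in \cite{COY,AL,KM}. To our knowledge, the mirror predictions for real loci in 3-folds with nontrivial anomaly have been proved only for $\chi\leq0$. Pandharipande-Solomon-Walcher \cite{PSW} proved the disk formula of \cite{W1} for the quintic, and Popa-Zinger \cite{PZ} treated annuli and Klein bottles. We know of no real version of the remodeling conjecture.

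\subsection{Summary of results}
Let $X$ be a smooth semi-projective toric Calabi-Yau 3-fold, with a real structure as in Section \ref{sec:real}.
\begin{enumerate}
\item[(i)] We formulate and prove a real remodeling theorem ({\bf Theorem \ref{thm:mirror}}). It computes $G_\chi$ for all $\chi\geq-1$ from the mirror curve and its involution. Additional Aganagic-Vafa branes are allowed.
\item[(ii)] We prove M1 for all $\chi$ and mirror curves of any genus ({\bf Theorem \ref{thm:hae}}).
\item[(iii)] We prove M2, including the leading coefficients ({\bf Theorem \ref{thm:gap}}).
\end{enumerate}
As in \cite{KW1}, and as for inner branes in \cite{FL}, the invariants are defined by a localization formula. We do not compare this formula with the construction of \cite{GZ1}. The formula needs a circle action which moves every compact toric curve (Assumption \ref{as}). The quintic case of M1 remains open.

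The plan of gluing the recursions attached to the vertices of the toric graph is that of \cite{EO2}. We carry it out with the loop equations of \cite{BEO}. Kernels twisted by an involution were used for other enumerative problems in \cite{GKL,FLM}. Our correction terms at the punctures are those of logarithmic topological recursion \cite{ABDKS}. The passage from a change of kernel to an anomaly equation follows \cite{EMO}.

\subsection{Outline of the paper}
Section \ref{sec:geometry} describes the real structures, and Section \ref{sec:GW} defines the invariants. Section \ref{sec:mirror} constructs the B-model and states the three theorems. They are proved in Sections \ref{sec:proof} and \ref{sec:proof2}. Section \ref{sec:formulae} contains examples.

\section{Geometry of Real Toric Calabi-Yau 3-Folds}\label{sec:geometry}

\subsection{Toric data}
Let $P\subset\bR^2$ be a convex lattice polygon with a regular triangulation into lattice triangles of area $1/2$. The cone over the triangulation is the fan of a smooth semi-projective toric Calabi-Yau 3-fold $X$. A lattice point $m\in P$ gives a divisor $D_m$, an interior edge $e$ gives a curve $C_e\cong\bP^1$, and a triangle $v$ gives a fixed point.

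We list the vertices $m_1,m_2,m_3$ of a triangle counterclockwise, with indices modulo $3$. A \emph{flag} $a=(v,i)$ is a triangle together with its side opposite to $m_i$. It is \emph{inner} if this side is an interior edge $e$, and \emph{outer} otherwise. If $a$ is inner, $a'$ denotes the other flag on $e$.

Given parameters $\hc_m$, put
\[
Q_e=\prod_m\hc_m^{\,D_m\cdot C_e},\qquad \tQ_e=(-1)^{n_e+1}Q_e .
\]
Here $n_e=D_m\cdot C_e$ for an endpoint $m$ of $e$. Its parity is the same for both endpoints.

\subsection{Real structures}\label{sec:real}
Let $\si\neq\mathrm{id}$ be an affine involution of $\bZ^2$ which preserves the triangulation. Let $\si_0$ be its linear part and put $\ep=\det\si_0$. So $\si$ is a reflection if $\ep=-1$, and a rotation by $\pi$ if $\ep=1$. The induced automorphism of $X$, composed with complex conjugation, is an antiholomorphic involution. We always take $\hc_{\si m}=\hc_m$.

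Choose $\gamma\in\bZ^2\setminus\{0\}$ with $\si_0\gamma=-\gamma$. The circle with cocharacter $\gamma$ commutes with the involution and preserves the Calabi-Yau form. Its weights at $v$ are determined by
\[
\gamma=w_1m_1+w_2m_2+w_3m_3,\qquad w_1+w_2+w_3=0 .
\]
For $a=(v,i)$ write $w_a=w_i$. Then $w_{\si a}=-w_a$ and $w_{a'}=-w_a$. We have $w_a=0$ exactly when the side $a$ is parallel to $\gamma$.

\begin{assumption}\label{as}
No interior edge is parallel to $\gamma$.
\end{assumption}

For $\ep=1$ this holds for generic $\gamma$. A triangle is \emph{degenerate} if one of its weights vanishes. Every triangle fixed by $\si$ is degenerate. If $\si e=e$, then $\si$ exchanges the two flags on $e$. We call $e$ \emph{real} if $\si e=e$ and $n_e$ is odd, and we choose a square root $Q_e^{1/2}$ for each real edge.

\section{Gromov-Witten Invariants}\label{sec:GW}

\subsection{Vertex contributions}
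For a flag $a=(v,i)$ with $w_a\neq0$ put $f_a=w_{i+1}/w_i$. For such flags $a_1,\dots,a_n$ at $v$ and integers $d_j>0$, the three-partition Hodge integral \cite{LLLZ,FL} is
\[
H^v_g(\vec a,\vec d\,)=\prod_{j=1}^n\frac{\prod_{k=1}^{d_j-1}(d_jf_{a_j}+k)}{(d_j-1)!}
\int_{\Mbar_{g,n}}\frac{(w_1w_2w_3)^{n-1}\prod_{i=1}^3\Lambda_g^\vee(w_i)}{\prod_{j=1}^n w_{a_j}(w_{a_j}-d_j\psi_j)},
\]
where $\Lambda_g^\vee(w)=w^g-\lambda_1w^{g-1}+\dots+(-1)^g\lambda_g$. As usual, the integral of $\prod_j(1-x_j\psi_j)^{-1}$ over $\Mbar_{0,n}$ means $(\sum x_j)^{n-3}$ for $n=1,2$. When $(g,n)=(0,2)$ the formula can have a removable singularity in the weights, and we extend it by continuity. Put
\[
F_v=\sum_{g\geq0,\ n\geq1}\frac{(-1)^{g-1}\hbar^{2g-2+n}}{n!}\sum_{\vec a,\vec d}H_g^v(\vec a,\vec d\,)\,p_{a_1,d_1}\cdots p_{a_n,d_n},
\]
and write $\pa_{a,d}=\pa/\pa p_{a,d}$. Virtual localization \cite{GP} expresses the closed potentials $F_g^X$, without constant maps, as
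\begin{equation}\label{eq:closed}
e^{\sum_g(-1)^{g-1}\hbar^{2g-2}F_g^X}=\exp\Big(-\sum_{e,d}d\,\tQ_e^d\,\pa_{a,d}\pa_{a',d}\Big)e^{\sum_vF_v}\Big|_{p=0}.
\end{equation}

\subsection{The real localization formula}
The real rule of \cite{W3,KW1} sums over the graphs of \eqref{eq:closed} which carry an involution covering $\si$. Each conjugate pair of vertices or edges is counted once. A fixed edge of the graph is a disk, and is weighted by a square root of the edge factor. Graphs with a fixed vertex, or with a fixed edge for which $dn_e$ is even, are omitted. This is Walcher's tadpole cancellation.

We write the rule in operator form and take it as the definition. Put $\nabla_{a,d}=\pa_{a,d}+\ep^{d-1}\pa_{\si a,d}$, and
\begin{equation}\label{eq:Z}
Z=\exp\Big(-\frac12\sum_{e,d}d\,\tQ_e^d\,\nabla_{a,d}\nabla_{a',d}-\sum_{e\text{ real}}\ \sum_{d\text{ odd}}Q_e^{d/2}\,\nabla_{a,d}\Big)e^{\frac12\sum_vF_v}.
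\end{equation}
In both sums $a$ is either flag on $e$. The sign $\ep^{d-1}$ appears because a reflection replaces $f_a$ by $-1-f_a$. The \emph{real potential} is
\[
G=\sum_\chi\hbar^\chi G_\chi=\log Z\,|_{p=0}.
\]
It includes the pairs of conjugate closed curves, which contribute $\frac12(-1)^{g-1}F_g^X$ to $G_{2g-2}$. Derivatives $\nabla_{a,d}$ of $\log Z$ at outer flags give the invariants with boundaries of winding number $d$ on conjugate pairs of Aganagic-Vafa branes.

\subsection{Topological recursion}
Consider a curve with meromorphic forms $du$ and $dy$. Let $R$ be a finite set of simple zeros of $du$ at which $dy$ is regular and nonzero. Let $B$ be a symmetric bidifferential whose only pole near $R\times R$ is the standard double pole on the diagonal. Write $z\mapsto\bz$ for the local involution at $r\in R$ which preserves $u$. Put $\om_{0,1}=y\,du$, $\om_{0,2}=B$, and
\[
\cQ_{g,n}(z,J)=\om_{g-1,n+2}(z,\bz,J)+\sum_{\substack{g_1+g_2=g\\J_1\sqcup J_2=J}}\om_{g_1,|J_1|+1}(z,J_1)\,\om_{g_2,|J_2|+1}(\bz,J_2),
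\]
where $J=(z_1,\dots,z_n)$. Let $\cQ'_{g,n}$ be this sum without the terms containing $\om_{0,1}$. The recursion of \cite{EO1} is
\begin{equation}\label{eq:TR}
\om_{g,n+1}(z_0,J)=\sum_{r\in R}\Res_{z=r}\frac{\int_{\bz}^zB(z_0,\cdot)}{2(y(z)-y(\bz))\,du}\,\cQ'_{g,n}(z,J).
\end{equation}
For $2g-2+n>0$, the \emph{stable} case, $\om_{g,n}$ is symmetric, has no residues, and is unchanged if a function of $u$ is added to $y$. For $\alpha$ holomorphic near $R$ put $\langle\alpha,\om\rangle=\sum_r\Res_r(\int\alpha)\,\om$. We use the following facts \cite{EO1,BEO,Ey}, all of which are local at $R$.
\begin{enumerate}
\item[(T1)] \emph{Loop equations.} For all $g,n\geq0$, the functions
\[
\big(\om_{g,n+1}(z,J)+\om_{g,n+1}(\bz,J)\big)/du\quad\text{and}\quad\cQ_{g,n}(z,J)/du^2
\]
of $z$ are holomorphic at each $r\in R$.
\item[(T2)] In the stable case $\om_{g,n}(z,\cdot)=\langle B(z,\cdot),\om_{g,n}\rangle$ and
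\[
\langle y\,du,\om_{g,n+1}\rangle=(2-2g-n)\,\om_{g,n}.
\]
The second equation defines $\om_{g,0}$ for $g\geq2$.
\item[(T3)] \emph{Change of kernel.} Let $\Phi(B,\alpha)=\exp\sum\hbar^{2g-2+n}\langle\alpha^{\otimes n},\om_{g,n}\rangle/n!$, summed over stable $(g,n)$. If the forms $\theta_i$ are holomorphic near $R$ and $\kappa$ is a symmetric matrix, then
\[
\Phi(B+\kappa^{ij}\theta_i\theta_j,\alpha)=e^{\frac12\kappa^{ij}\pa_{s^i}\pa_{s^j}}\,\Phi(B,\alpha+s^i\theta_i)\big|_{s=0}.
\]
\end{enumerate}

\subsection{The vertex as a spectral curve}
For a triangle $v$ let $\Si_v\subset\bP^2$ be the line $x_1+x_2+x_3=0$, and put $u=\sum_iw_i\log x_i$. The flag $a=(v,i)$ corresponds to the \emph{puncture} $x_i=0$. If $w_a\neq0$, define near this puncture
\begin{equation}\label{eq:xi}
\xi_a=-\frac{x_i}{x_{i-1}}\Big(-\frac{x_{i+1}}{x_{i-1}}\Big)^{f_a},\qquad y_a=\frac1{w_a}\log\Big(-\frac{x_{i+1}}{x_{i-1}}\Big),
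\end{equation}
with the principal branches. Then $du=w_a\,d\log\xi_a$, and the functions $y_a$ differ by affine functions of $u$. The form $du$ has one simple zero $r_v$ if $v$ is nondegenerate, and no zero otherwise. Let $\om^v_{g,n}$ be given by \eqref{eq:TR} with the kernel $B_v=dz\,dz'/(z-z')^2$. For degenerate $v$ the stable forms vanish.

Write $[a,d]\,\alpha$ for the coefficient of $d(\xi_a^d)$ in the Laurent expansion of a form $\alpha$. In $[a,d]\,\om^v_{0,1}$ we use the branch $y_a$. The next theorem is the remodeling theorem for $\bC^3$.

\begin{theorem}[\cite{Ch,Zh,EO2}]\label{thm:vertex}
If $v$ is nondegenerate, then for all $g\geq0$ and $n\geq1$
\[
[a_1,d_1]\cdots[a_n,d_n]\,\om^v_{g,n}=(-1)^{g-1}H^v_g(\vec a,\vec d\,).
\]
For stable $(g,n)$, equivalently,
\[
\om^v_{g,n}=(-1)^{g-1}(w_1w_2w_3)^{n-1}\sum_{\vec k}\int_{\Mbar_{g,n}}\prod_i\Lambda_g^\vee(w_i)\prod_j\psi_j^{k_j}\cdot\prod_jd\big(-\pa_u^{k_j+1}y(z_j)\big).
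\]
\end{theorem}

Now let $v$ be degenerate. By continuity the first formula still holds for $(0,1)$ and $(0,2)$. The stable $H^v_g$ vanish for $n\geq2$. Let $o$ be the puncture of weight zero, put $w_o=1/\Res_ody$, and define
\begin{equation}\label{eq:lo}
\ell_o(\alpha)=\Big(\frac1{\hbar w_o\pa_u}-\frac1{2\sinh(\hbar w_o\pa_u/2)}\Big)\Big(\int\alpha\Big)\Big|_o .
\end{equation}
The operator in parentheses is an odd power series in $\hbar\pa_u$. By Mumford's relation and the $\lambda_g$ formula, $\sum_g\lambda^{2g-1}H^v_g(a,d)=1/(2d\sin(d\lambda/2))$ when $f_a=0$. When $f_a=-1$ there is an extra sign $(-1)^{d-1}$. Expanding $B_v$ at the puncture $a$, we get in both cases
\begin{equation}\label{eq:deg}
\sum_{g\geq1}(-1)^{g-1}\hbar^{2g-1}H^v_g(a,d)=[a,d]\,\ell_o(B_v).
\end{equation}

\section{The Mirror Theorems}\label{sec:mirror}

\subsection{The mirror curve and the mirror map}
Let $H=\sum_{m\in P}c_mx^m$ with $c_{\si m}=c_m$. The \emph{mirror curve} $C$ is the closure of $\{H=0\}$ in the toric surface of $P$. The map $\si_0$ induces a holomorphic involution $\iota$ of $C$. Choose $\gamma'\in\bQ^2$ with $\det(\gamma,\gamma')=1$ and $\si_0\gamma'=-\ep\gamma'$, and put
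\[
u=\log x^\gamma,\qquad y=\log x^{\gamma'}.
\]
Then $\iota^*du=-du$ and $\iota^*(y\,du)=\ep\,y\,du$. We call a form $\alpha$ \emph{equivariant} if $\iota^*\alpha=\ep\alpha$.

The large radius limit is $\tau\to0$, where $c_m=\tau^{\varphi(m)}c_m^0$ and $\varphi$ is a $\si$-invariant integral convex function inducing the triangulation. Let $A_m$ be the constant term of $\log(H/c_mx^m)$ on a torus where $c_mx^m$ dominates the other terms. This is the series $A_i(q)$ of \cite{FL}, and the \emph{mirror map} is
\[
\hc_m=c_m\,e^{A_m}.
\]

For a triangle $v$ put $\hx_i=\hc_{m_i}x^{m_i}$. Define $\xi_a$ and $\hy_a$ on $C$ by \eqref{eq:xi}, with $\hx_i$ in place of $x_i$. Then $\hy_a-y$ is an affine function of $u$. Let $\Si_v^\circ$ be $\Si_v$ with small discs removed around $r_v$ and around the punctures of nonzero weight.

\begin{lemma}\label{lem:sew}
For small $\tau$ there are disjoint embeddings $\Si_v^\circ\to C$ which depend holomorphically on $\tau$ and preserve $du$ and the functions $\xi_a$. They have the following properties.
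\begin{enumerate}
\item[(a)] The complement of the images consists of a disc with one simple zero of $du$ for each nondegenerate $v$, a disc with coordinate $\xi_a$ for each outer flag with $w_a\neq0$, and an annulus, the \emph{neck}, for each $e$. On the neck $\xi_a$ is a coordinate, $\xi_a\xi_{a'}=\tQ_e$ and $\hy_a=\hy_{a'}$.
\item[(b)] The function $\hy_a-y_a$ is holomorphic on $\Si_v^\circ$, independent of $a$, and zero at $\tau=0$.
\item[(c)] The form $\hy_a\,du$ has zero period on the circle $|\xi_a|=\mathrm{const}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates $\hx_i$ the equation of $C$ tends to that of $\Si_v$. So the curves $C$ degenerate to the nodal curve $\bigcup_v\Si_v$. The implicit function theorem gives embeddings which take $\prod x_i^{w_i}$ to $\prod\hx_i^{w_i}$.

Let $a=(v,i)$ be inner, let $\hx'$ be the monomial of the vertex on the other side of $e$, and put $n=D_{m_{i+1}}\cdot C_e$. Then $f_{a'}=f_a-n-1$, so
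\[
\xi_a\xi_{a'}=(-1)^{n+1}\,\hx_i\,\hx'\,\hx_{i+1}^{\,n}\,\hx_{i-1}^{-n-2}=\tQ_e .
\]
Near the node, the equation $H=0$ can be solved for $Y=-\hx_{i+1}/\hx_{i-1}$ as a holomorphic function of $(\xi_a,\xi_{a'},\tau)$ with value $1$ at the origin. This gives the neck. Outer flags are treated in the same way, and (a) follows.

For any flag, let $\hx_i/\hx_{i-1}$ run over a small circle. Then $H$ has exactly one root with $\frac12<|Y|<2$. Compare the constant terms of $\log H$ on $|Y|=\frac12$ and on $|Y|=2$ by Jensen's formula. The mean of $\log(-c_{m_{i+1}}x^{m_{i+1}}/c_{m_{i-1}}x^{m_{i-1}})$ at this root is $A_{m_{i-1}}-A_{m_{i+1}}$. Hence the mean of $\log Y$ is zero, which proves (c).

For a flag of weight zero, the same computation gives $Y=1$ at the puncture of $C$. So the embedding sends $o$ to this puncture, and $\hy_a-y_a$ is regular there. The differences $\hy_a-\hy_b$ and $y_a-y_b$ are the same affine function of $u$. This proves (b).
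\end{proof}

We regard $\Si^\circ=\bigsqcup_v\Si_v^\circ$ as a subset of $C$. Near a flag $a$ we take $\om_{0,1}=\hy_a\,du$.

\subsection{The real recursion}
Let $B$ be the Bergman kernel of $C$ with zero periods on the necks. It is holomorphic in $\tau$ on $\Si^\circ\times\Si^\circ$, with limit $\sum_vB_v$ \cite{Fa}. Put
\[
B^\ep(z,z')=B(z,z')+\ep B(z,\iota z').
\]
The involution acts freely on the set $R$ of zeros of $du$. From now on $\om_{g,n}$ denotes the forms \eqref{eq:TR} for the kernel $B^\ep$ and \emph{one point from each orbit} in $R$. The pairing $\langle\ ,\ \rangle$ is taken over the same points. By induction the $\om_{g,n}$ are equivariant in each variable and independent of the chosen points. In particular (T1) holds at every point of $R$.

\begin{lemma}\label{lem:var}
Normalize $B$ on any $\iota$-invariant Lagrangian subspace of $H_1(C)$. Let a dot denote a derivative in the moduli at fixed $u$. Suppose that $\dot y\,du\equiv\int_bB^\ep$ modulo $\bC\,du$, where $b$ is a linear combination of cycles and of paths between punctures. Then $\dot\om_{g,n}=\int_b\om_{g,n+1}$ for $(g,n)=(0,2)$ and for all stable $(g,n)$.
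\end{lemma}

\begin{proof}
Let $n\geq1$ and argue by induction on $2g-2+n$. Differentiate (T1), and also integrate (T1) over $b$ in its last variable. Subtracting, we see that $\alpha=\dot\om_{g,n}-\int_b\om_{g,n+1}$, as a form in the first variable, satisfies
\begin{equation}\label{eq:lin}
\frac{\alpha(z)+\alpha(\bz)}{du}\ \text{ and }\ \frac{y(\bz)\alpha(z)+y(z)\alpha(\bz)}{du}\ \text{ are holomorphic at $R$.}
\end{equation}
Then $(y(z)-y(\bz))\,\alpha(z)/du$ is holomorphic, so $\alpha$ is holomorphic at $R$. It has no other poles, and its periods on the Lagrangian subspace vanish. Hence $\alpha=0$.

For $n=0$, differentiate the definition of $\om_{g,0}$ and use (T2):
\[
(2-2g)\,\dot\om_{g,0}=\int_b\om_{g,1}+\int_b\langle y\,du,\om_{g,2}\rangle=(2-2g)\int_b\om_{g,1}.\qedhere
\]
\end{proof}

For a lattice point $m$, let $b_m$ be the chain on $C$ which crosses each $\Si_v$ with $m=m_i$ from the puncture $x_{i-1}=0$ to the puncture $x_{i+1}=0$. It is a cycle if $m$ is interior, and a path between punctures otherwise. For a $\si$-invariant real function $\nu$ on the lattice points put
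\[
b_\nu=\frac12\sum_m\nu(m)\,b_m,\qquad \pa_\nu=\sum_m\nu(m)\,\hc_m\frac{\pa}{\pa\hc_m}.
\]
Lemma \ref{lem:div} will show that $\pa_\nu$ and $b_\nu$ satisfy the hypothesis of Lemma \ref{lem:var}. It will also show that there is a function $\om_{1,0}$ with $\pa_\nu\om_{1,0}=\int_{b_\nu}\om_{1,1}$.

\subsection{The B-brane and the mirror theorem}
The neck of a real edge contains two points $p_e^\pm$ given by $\xi_a=\pm Q_e^{1/2}$. If $\ep=1$ they are fixed by $\iota$. If $\ep=-1$ they lie on $\hx_i+\hx'=0$, in the notation of the proof of Lemma \ref{lem:sew}. In both cases they depend algebraically on $c$, and $u(p_e^\pm)$ is constant. Define functionals on forms by
\[
\ell_0=-\frac14\sum_{e\text{ real}}\int_{p_e^-}^{p_e^+},\qquad \ell_{\log}=\frac12\sum_o\ell_o,\qquad \ell=\ell_0+\ell_{\log}.
\]
The paths lie in the necks, and $o$ runs over the punctures of weight zero. The B-model potential is
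\begin{equation}\label{eq:calG}
\sum_{\chi\geq-1}\hbar^\chi\cG_\chi=\sum_{(g,n)\neq(0,0)}\frac{\hbar^{2g-2+n}}{n!}\,\ell^{\otimes n}(\om_{g,n}).
\end{equation}
Two terms need a regularization. In $\ell_o(\om_{0,1})$ we subtract $w_o^{-1}\log(1-\xi)$ from $y$, where $\xi=e^{(u-u(o))/w_o}$. In $\ell^{\otimes2}(\om_{0,2})$ we subtract $d\xi\,d\xi'/(\xi-\xi')^2$ from $B$ whenever both arguments lie near the same $o$, or in the same neck, where $\xi=\xi_a$.

\begin{theorem}[Real mirror theorem]\label{thm:mirror}
Under Assumption \ref{as}, the following hold for the expansions at large radius.
\begin{enumer}
\item[(a)] $G_{-1}=\cG_{-1}$, the difference $G_0-\cG_0$ is an affine function of the $\log\hc_m$, and $G_\chi-\cG_\chi$ is constant for every $\chi\geq1$.
\item[(b)] If $n\geq1$ and $a_1,\dots,a_n$ are outer flags of nonzero weight, then
\[
\nabla_{a_1,d_1}\cdots\nabla_{a_n,d_n}\log Z\big|_{p=0}=\sum_{g,k}\frac{\hbar^{2g-2+n+k}}{k!}\,[a_1,d_1]\cdots[a_n,d_n]\,\ell^{\otimes k}(\om_{g,n+k}).
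\]
\end{enumer}
\end{theorem}

The coefficient of $\hbar^{-1}$ in (b) is the disk formula of \cite{FL} for an outer brane.

\subsection{The extended holomorphic anomaly equation}
Let $\cM$ be the connected moduli space of the data $(c,p_e^\pm)$ which contains the large radius region and on which the following hold: $C$ is smooth and transverse to the toric boundary, and the zeros of $du$ are simple, lie in the torus, and differ from the $p_e^\pm$. Zeros of $du$ at fixed points of $\iota$ have even order, so $\iota$ acts freely on $R$ throughout $\cM$.

The form $\eta=\ell_0(B^\ep)$ is a differential of the third kind, with residues $\mp\frac12$ at $p_e^\pm$. Let $\cP\to\cM$ be the algebraic affine bundle of equivariant pairs $(B',\eta')$ with $B'$ symmetric and with the same poles as $(B^\ep,\eta)$. For $\chi\geq1$ define $\cG_\chi(B',\eta')$ as the coefficient of $\hbar^\chi$ in
\begin{equation}\label{eq:GP}
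\log\Phi\big(B',\eta'+\ell_{\log}(B')\big)+\hbar^{-1}\ell_{\log}(\om_{0,1})+\ell_{\log}(\eta')+\tfrac12\ell_{\log}^{\otimes2}(B').
\end{equation}
By (T2), $\cG_\chi(B^\ep,\eta)=\cG_\chi$.

The bundle $\cP$ has a canonical real-analytic section $(\widehat B,\widehat\eta)$. Here $\widehat B$ is obtained from the Schiffer kernel as $B^\ep$ is from $B$, and $\widehat\eta$ is the form with purely imaginary periods. Put
\[
\hG_\chi=\cG_\chi(\widehat B,\widehat\eta),\qquad\chi\geq1 .
\]

To write this section explicitly, let $\nu_i$ run over the characteristic functions of the $\si$-orbits of interior lattice points. Put
\[
\pa_i=\pa_{\nu_i},\qquad\theta_i=\int_{b_{\nu_i}}B^\ep,\qquad T_{ij}=\int_{b_{\nu_i}}\theta_j,\qquad V_i=\ell_0(\theta_i).
\]
The $\theta_i$ form a basis of the equivariant holomorphic forms. Their periods on the necks are imaginary. So $T$ is the period matrix, $C_{ijk}=\pa_iT_{jk}$ is the Yukawa coupling, and $V$ is the normal function of the divisor $\sum_e(p_e^+-p_e^-)$. Imaginary constants in $T$ and $V$ will play no role. The Riemann bilinear relations give
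\begin{equation}\label{eq:kappa}
\widehat B=B^\ep+\kappa^{ij}\theta_i\theta_j,\quad\widehat\eta=\eta+\delta^i\theta_i,\qquad\kappa=-(T+\overline T)^{-1},\quad\delta=\kappa(V+\overline V).
\end{equation}
Let $D$ be the Levi-Civita connection of the K\"ahler metric $\kappa^{-1}$, which we also use to raise indices. The infinitesimal invariant of $V$ is
\[
\Delta_{ij}=\pa_iV_j+C_{ijk}\delta^k.
\]
Finally put $\hG_0=\cG_0+\frac12\log\det\kappa+\frac12\delta^i(V_i+\overline V_i)$.

\begin{theorem}[Extended holomorphic anomaly equation]\label{thm:hae}
Let $\chi\geq1$.
\begin{enumerate}
\item[(a)] $\cG_\chi(B',\eta')$ is a regular algebraic function on $\cP$. In particular $\hG_\chi$ is a single-valued real-analytic function on $\cM$.
\item[(b)] Near large radius $\hG_\chi$ is a polynomial in $\kappa$ and $\delta$ with holomorphic coefficients. Its value at $\kappa=\delta=0$ is $G_\chi$, up to a constant.
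\item[(c)] With the convention $D_j\pa_k\hG_{-1}=\Delta_{jk}$,
\[
\bar\pa_{\bar i}\hG_\chi=\frac12\overline C{}^{\,jk}_{\bar i}\Big(D_j\pa_k\hG_{\chi-2}+\sum_{\substack{\chi_1+\chi_2=\chi-2\\\chi_1,\chi_2\geq0}}\pa_j\hG_{\chi_1}\,\pa_k\hG_{\chi_2}\Big)+\overline\Delta{}^{\,j}_{\bar i}\,\pa_j\hG_{\chi-1}.
\]
\end{enumerate}
\end{theorem}

Up to normalization, (c) is the equation of \cite{W3,KW1} for the total amplitude.

\subsection{The conifold gap}
For $X=K_{\bP^2}$ take
\[
H=1+x_1+x_2+x_3,\qquad x_1x_2x_3=q,
\]
and let $\iota$ exchange $x_1$ and $x_2$. Then $\ep=-1$ and $u=\log(x_1/x_2)$. The set $R$ consists of the two points with $x_3=-1/3$. The points $p^\pm$ are given by $x_1=-x_2=\pm q^{1/2}$ and $x_3=-1$. So $\cM$ is the $q^{1/2}$-line with $q\neq0,-1/27$.

At $q=-1/27$ the curve has a node. The flat coordinate there is $t=\frac1{2\pi i}\oint y\,du$, integrated over the vanishing cycle. Let $B_c^\ep$ be the kernel normalized on this cycle. Let $\eta_c=\ell_0(B_c^\ep)$, where the path from $p^-$ to $p^+$ now avoids the node. The pair $(B_c^\ep,\eta_c)$ is the holomorphic limit of $(\widehat B,\widehat\eta)$ at the conifold point.

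\begin{theorem}[Conifold gap]\label{thm:gap}
For $\chi\geq1$ we have $\cG_\chi(B_c^\ep,\eta_c)=k_\chi t^{-\chi}+O(1)$ as $t\to0$. Here $k_\chi\hbar^\chi t^{-\chi}$ is the term of order $\hbar^\chi$ in
\[
\frac1{4\sinh(\hbar\pa_t/2)\sinh(\hbar\pa_t)}\log t .
\]
In particular $k_\chi=0$ for odd $\chi$, $k_2=-53/3840$ and $k_4=599/64512$.
\end{theorem}

\section{Proof of Theorem \ref{thm:mirror}}\label{sec:proof}

\subsection{Feynman rules}
Let $\iota$ act on $\bigsqcup_v\Si_v$ by permuting the coordinates as $\si$ permutes the lattice points. From \eqref{eq:xi},
\[
\iota^*du=-du,\qquad\iota^*\xi_{\si a}=\ep\,\xi_a,\qquad\iota^*(y_{\si a}du)=\ep\,y_a\,du .
\]
Therefore $[\si a,d]=\ep^{d-1}[a,d]$ on equivariant forms. Put
\[
\om^0_{g,n}=\frac12\prod_{j=1}^n(1+\ep\iota_j^*)\sum_v\om^v_{g,n},
\]
where $\iota_j$ acts on the $j$-th variable. A nondegenerate $v$ is not fixed by $\si$, so $\om^0_{g,n}$ restricts to $\om^v_{g,n}$ on $\Si_v^n$. By equivariance, the forms $\om^0_{g,n}$ satisfy (T1) at every $r_v$.

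Define the \emph{bulk theory} by dropping from \eqref{eq:Z} the sum over real edges and the terms of positive genus at degenerate triangles. We restore these in Section \ref{sec:leaves}. By Theorem \ref{thm:vertex}, the $\nabla$-derivatives of $\frac12\sum_vF_v$ at $p=0$ are then the coefficients of the forms $\om^0_{g,n}$.

Let $W_{g,n}$ be the sum over connected graphs of genus $g$ with $n$ labelled legs, with the following weights.
\begin{itemize}
\item A vertex of genus $g'$ and valence $n'\geq1$ carries $\om^0_{g',n'}$.
\item The $j$-th leg is the variable $z_j$.
\item An edge applies $-\frac12\sum_{a\text{ inner}}\sum_dd\,\tQ_e^d\,[a,d]\otimes[a',d]$ to its two ends.
\item Each graph is divided by the order of its automorphism group.
\end{itemize}
Every edge is divisible by $\tau$, so $W_{g,n}$ is a formal power series in $\tau$. Its coefficients are meromorphic forms, except for the leading term of $W_{0,1}$. By Wick's theorem the bulk potential is $\sum_g\hbar^{2g-2}W_{g,0}$, and its $\nabla$-derivatives are the coefficients of the $W_{g,n}$.

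\subsection{The bulk correlators}
We consider families $W_{g,n}$, $n\geq1$, of forms on $(\Si^\circ)^n$ with coefficients in $\bC[[\tau]]$. We impose three conditions.
\begin{enumerate}
\item[(H)] $W_{0,1}-\om^0_{0,1}$ and $W_{0,2}-\om^0_{0,2}$ are holomorphic and divisible by $\tau$. The stable forms are holomorphic.
\item[(N)] Let $w_a\neq0$. In the first variable, the polar part of the Laurent series of $W_{g,n}$ in $\xi_a$ is
\[
\sum_{d>0}\big([a',d]\,W_{g,n}\big)\,d\big((\tQ_e/\xi_a)^d\big)
\]
if $a$ is inner, and zero if $a$ is outer.
\item[(L)] The two functions in (T1), which are defined on an annulus around $r_v$, extend holomorphically to the disc.
\end{enumerate}

\begin{lemma}\label{lem:unique}
At most one family satisfies {\rm(H)}, {\rm(N)} and {\rm(L)}.
\end{lemma}

\begin{proof}
Suppose that two families differ. Choose $(g,n)$ with $2g-2+n$ minimal for which they do. Let $\alpha$ be the lowest nonzero coefficient in $\tau$ of the difference, as a form in the first variable. By (H) it is holomorphic on $\Si^\circ$. Since $\tau$ divides $\tQ_e$, condition (N) shows that it extends over the punctures. By (L) it satisfies \eqref{eq:lin} at each $r_v$, so it extends over $r_v$ too. It is then a holomorphic form on a union of projective lines. So $\alpha=0$, a contradiction.
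\end{proof}

\begin{proposition}\label{prop:bulk}
For $n\geq1$, the graph sum $W_{g,n}$ is the Taylor expansion in $\tau$ of $\om_{g,n}$ on $(\Si^\circ)^n$.
\end{proposition}

\begin{proof}
We check the three conditions for both families.

For $\om_{g,n}$, condition (H) follows from Lemma \ref{lem:sew}(b) and the degeneration of $B$. These forms are holomorphic on the necks and on the discs around the punctures of nonzero weight. They have zero periods there, by Lemma \ref{lem:sew}(c) and the normalization of $B$. Since $\xi_a\xi_{a'}=\tQ_e$, this is (N). The disc around $r_v$ contains exactly one zero of $du$, and the embedding preserves $du$. So (T1) gives (L).

For the graph sum, (H) is clear. A pole in $z_1$ at the puncture $a$ can only come from a vertex of type $(0,2)$ which joins the first leg to an edge. The polar part of $[b,d]\,\om^0_{0,2}(z_1,\cdot)$ is $\xi_a^{-d-1}d\xi_a$ if $b=a$, is $\ep^{d-1}$ times this if $b=\si a$, and is zero otherwise. The two contributions add up and cancel the factor $\frac12$ in the edge. Removing the vertex leaves an arbitrary graph for $W_{g,n}$. So the polar part is
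\[
-\sum_dd\,\tQ_e^d\,\xi_a^{-d-1}d\xi_a\cdot[a',d]\,W_{g,n},
\]
which is (N).

The first half of (L) holds graph by graph. For the second half, consider the graphs and pairs of graphs which contribute to $\cQ_{g,n}$. The legs $z$ and $\bz$ lie on one vertex or on two. Merge these into a single marked vertex. The result is a sum over connected graphs in which the marked vertex carries an expression $\cQ_{g',n'}$ formed from the $\om^0$. Each such expression satisfies (T1), and taking coefficients in its other variables preserves this property.

Lemma \ref{lem:unique} now applies.
\end{proof}

\subsection{The bulk free energies}
\begin{lemma}\label{lem:div}
At fixed $u$ we have $\pa_\nu(y\,du)\equiv\int_{b_\nu}B^\ep$ modulo $\bC\,du$. For $g\geq1$, the difference $\pa_\nu W_{g,0}-\int_{b_\nu}\om_{g,1}$ is constant.
\end{lemma}

\begin{proof}
Let $b_{v,i}$ be the path in $\Si_v$ from $x_{i-1}=0$ to $x_{i+1}=0$. We claim that for $n\geq1$
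\begin{equation}\label{eq:string}
\int_{b_{v,i}}\om^v_{g,n+1}=w_i\sum_{j=1}^n\pa_{u_j}\om^v_{g,n},
\end{equation}
modulo $\bC\,du$ when $(g,n)=(0,1)$. In that case both sides are $d\log(x_{i+1}/x_{i-1})$. For degenerate $v$, both sides vanish in the remaining cases. For nondegenerate $v$, the integral of $d(-\pa_u^{k+1}y)$ over $b_{v,i}$ is $w_i/(w_1w_2w_3)$ if $k=0$, and zero if $k>0$. So the claim follows from Theorem \ref{thm:vertex} and the string equation on $\Mbar_{g,n+1}$.

We may apply $[a,d]$ to \eqref{eq:string}. When $(g,n)=(0,1)$ this creates a pole at the puncture $a$. The identity stays true if we evaluate a primitive at that puncture by taking its constant term in $\xi_a$.

On each neck, $\om_{g,n+1}$ has a single-valued primitive, and its constant terms in $\xi_a$ and in $\xi_{a'}$ agree. So $\int_{b_m}\om_{g,n+1}$ is the sum of the regularized integrals over the paths $b_{v,i}$. These depend only on the restriction to $\Si^\circ$, so by Proposition \ref{prop:bulk} we may compute them graph by graph.

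Put $h_v=\sum_i\nu(m_i)w_i$. The function $\log\prod\hx_i^{w_i}$ equals $u+\sum_iw_i\log\hc_{m_i}$. This has two consequences. First,
\[
\pa_\nu\log Q_e=h_v/w_a+h_{v'}/w_{a'},
\]
where $v$ and $v'$ are the triangles of $a$ and $a'$. Second, $\pa_\nu$ at fixed $u$ equals $\pa_\nu$ at a fixed point of $\Si_v^\circ$, plus $h_v\pa_u$.

The vector field $h_v\pa_u$ is $\iota$-invariant. By \eqref{eq:string}, adding a leg to a graph in all possible ways and integrating it over $b_\nu$ applies $h_v\pa_u$ to every other half-edge. Since $[a,d]\,\pa_u=(d/w_a)[a,d]$, an edge of degree $d$ over $e$ is multiplied by $d\,\pa_\nu\log Q_e$. Each leg is differentiated by $h_v\pa_u$. Together these operations are $\pa_\nu$ at fixed $u$.

For $W_{0,1}$ this gives the first assertion. For $W_{g,0}$ it gives the second. The constant comes from the graph with one leg and no edge.
\end{proof}

Thus $\om_{1,0}$ exists, and it differs from $W_{1,0}$ by an affine function of the $\log\hc_m$. For $g\geq2$, Lemmas \ref{lem:var} and \ref{lem:div} show that $W_{g,0}-\om_{g,0}$ is such an affine function. It is a power series in $\tau$, so it is constant.

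\subsection{Boundaries and degenerate vertices}\label{sec:leaves}
We now restore the terms dropped from \eqref{eq:Z}.

A real edge adds to the graphs a univalent vertex which applies $-\sum_{d\text{ odd}}Q_e^{d/2}[a,d]$. On its neck, an equivariant holomorphic form with zero period has the expansion
\[
\alpha=\sum_{d>0}([a,d]\,\alpha)\,\big(d(\xi_a^d)+\ep^{d-1}d(\xi_{a'}^d)\big).
\]
Hence
\[
\int_{p_e^-}^{p_e^+}\alpha=4\sum_{d\text{ odd}}Q_e^{d/2}\,[a,d]\,\alpha .
\]
So the new vertices apply $\ell_0$ to the legs of the bulk correlators.

This argument applies to $B^\ep$ with both arguments in one neck, once $d\xi\,d\xi'/(\xi-\xi')^2$ and its $\iota$-transform are subtracted. The subtraction changes none of the coefficients $[a,d][a,d']$ with $d,d'>0$.

By \eqref{eq:deg}, the terms of positive genus at the degenerate triangles are the same as vertices of type $(0,2)$ with $\ell_{\log}$ applied to one leg. Conversely, in the bulk theory a leg on a degenerate triangle lies on a vertex of type $(0,1)$ or $(0,2)$. So applying $\ell_{\log}$ to legs produces exactly the required graphs, together with the edgeless graphs $\ell_{\log}(\om^0_{0,1})$ and $\ell_{\log}^{\otimes2}(\om^0_{0,2})$. These two are removed by the regularization in \eqref{eq:calG}. Replacing $\hy_a$ by $y$ in $\ell_o(\om_{0,1})$ changes only the coefficient of $\hbar^0$, by an affine function of the $\log\hc_m$.

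Therefore
\[
G=\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\,\ell^{\otimes n}(W_{g,n}),
\]
up to this affine function. The same formula holds with additional legs. Proposition \ref{prop:bulk} and the comparison of $W_{g,0}$ with $\om_{g,0}$ now give Theorem \ref{thm:mirror}. \qed

\section{Proofs of Theorems \ref{thm:hae} and \ref{thm:gap}}\label{sec:proof2}

\subsection{Proof of Theorem \ref{thm:hae}}
Each coefficient of \eqref{eq:GP} is a finite sum of residues at $R$ and of derivatives at the punctures $o$. It is a polynomial in finitely many Taylor coefficients of $B'$ and $\eta'$. Its coefficients are regular on $\cM$, and do not depend on the branches of $u$ and $y$ or on the representatives in $R$. This proves (a). Part (b) follows from \eqref{eq:kappa} and Theorem \ref{thm:mirror}.

For (c), treat $\kappa$ and $s$ as independent variables. Put
\[
L(\kappa,s)=\sum_{\chi\geq1}\hbar^\chi\,\cG_\chi(B^\ep+\kappa^{ij}\theta_i\theta_j,\ \eta+s^i\theta_i),
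\]
and write $L_i=\pa_{s^i}L$ and $L_{ij}=\pa_{s^i}\pa_{s^j}L$. By (T3),
\begin{equation}\label{eq:heat}
e^{L(\kappa,s)}=e^{\frac12\kappa^{ij}\pa_{s^i}\pa_{s^j}}\,e^{L(0,s)}.
\end{equation}
Indeed, $e^{L(0,s)}$ contains the factor $\exp(s^i\ell_{\log}(\theta_i))$. Moving this factor through the operator produces the changes in $\ell_{\log}(B')$ and $\frac12\ell_{\log}^{\otimes2}(B')$.

We have $\pa_i(y\,du)=\theta_i$. To see this, note that both sides are holomorphic and that they differ by a multiple of $du$, which has poles. The functional $\ell$ is defined at fixed values of $u$. So Lemma \ref{lem:var} and (T2) give
\[
L(0,s)=\sum_{\chi+n>0}\frac{\hbar^{\chi+n}}{n!}\,(s^i\pa_i)^n\cG_\chi ,
\]
where we read $\pa_i\pa_j\cG_{-2}$ as $T_{ij}$ and $\pa_i\cG_{-1}$ as $V_i$. It follows that
\[
(\pa_{s^i}-\hbar\pa_i)L(0,s)=\hbar\big(\pa_i\cG_0+s^j\pa_iV_j+\tfrac12C_{ijk}s^js^k\big).
\]
Conjugation by the operator in \eqref{eq:heat} replaces $s^j$ by $s^j+\kappa^{jk}\pa_{s^k}$. We obtain
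\begin{equation}\label{eq:PDE}
L_i=\hbar\big(d_iL+\pa_i\cG_0+\tfrac12C_{ijk}\kappa^{jk}+s^j\pa_iV_j+\tfrac12C_{ijk}s^js^k\big),
\end{equation}
where
\[
d_i=\pa_i+\kappa^{jl}C_{ilm}\kappa^{mk}\,\pa_{\kappa^{jk}}+\kappa^{kl}\big(\pa_iV_l+C_{ijl}s^j\big)\,\pa_{s^k}.
\]

Now let $\kappa$ and $s=\delta$ be as in \eqref{eq:kappa}. Then
\[
\pa_i\kappa^{jk}=\kappa^{jl}C_{ilm}\kappa^{mk},\qquad\pa_i\delta^k=\kappa^{kl}\Delta_{il}.
\]
So $d_i$ becomes the total holomorphic derivative, and the last four terms of \eqref{eq:PDE} add up to $\pa_i\hG_0$. With $\hG=\sum_{\chi\geq0}\hbar^\chi\hG_\chi$, we get $L_i=\hbar\,\pa_i\hG$.

Next differentiate \eqref{eq:PDE} in $s^j$ before specializing. The Christoffel symbols of $D$ are $-\kappa^{kl}C_{ijl}$, so
\[
L_{ij}=\hbar^2D_i\pa_j\hG+\hbar\,\Delta_{ij}.
\]
Finally, $\bar\pa_{\bar i}\kappa^{jk}=\overline C{}^{\,jk}_{\bar i}$ and $\bar\pa_{\bar i}\delta^j=\overline\Delta{}^{\,j}_{\bar i}$. By \eqref{eq:heat},
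\[
\bar\pa_{\bar i}L=\tfrac12\overline C{}^{\,jk}_{\bar i}\,(L_{jk}+L_jL_k)+\overline\Delta{}^{\,j}_{\bar i}\,L_j .
\]
The coefficient of $\hbar^\chi$ is (c) near large radius. It extends to $\cM$ by real-analytic continuation. \qed

\subsection{Proof of Theorem \ref{thm:gap}}
In this subsection $\om_{g,n}$ is formed with the kernel $B_c^\ep$.

\subsubsection*{Step 1: the correlators are bounded away from the node}
Near the node $\iota(u,y)=(-u,y)$. By Weierstrass preparation, $C$ is given there by
\[
(y-y_0(u))^2=M(u)\,(u^2-a),\qquad M(0)\neq0,
\]
where $a$ and $t$ are both local coordinates at the conifold point. The part $N$ of $C$ over a small disc $|u|<\rho$ is an annulus containing $R$. The involution $z\mapsto\bz$ is defined on all of $N$.

The kernel $B_c^\ep$ has a limit as $t\to0$ away from the node \cite{Fa}, and it has zero period on the core of $N$. So for $z_0$ outside $N$, the integral $\int_{\bz}^zB_c^\ep(z_0,\cdot)$ is single-valued on $N$. It is bounded on $\pa N$ as $t\to0$.

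When $z_0$ and $J$ lie outside $N$, the integrand of \eqref{eq:TR} has no poles in $N$ except at $R$. The only other candidates are the solutions of $\bz=\iota z$. This equation forces $u=0$, hence $\iota z=z$, hence $z\in R$. The residues at the two points of $R$ are equal, so \eqref{eq:TR} is half of a contour integral over $\pa N$. We use smaller values of $\rho$ for the inner integrals. By induction, every $\om_{g,n}$ with $n\geq1$ is bounded away from the node as $t\to0$.

The functional $\ell$ is supported away from the node. So $\cG_\chi(B_c^\ep,\eta_c)$ is bounded for odd $\chi$, and it equals $\om_{g,0}+O(1)$ for $\chi=2g-2$.

\subsubsection*{Step 2: the gap}
Let $g\geq2$. The form $\theta=\pa_t(y\,du)$ is holomorphic, so it is the integral of $B_c^\ep$ over a multiple of a cycle. By Lemma \ref{lem:var} and (T2),
\[
(2-2g-t\pa_t)\,\om_{g,0}=\langle y\,du-t\theta,\ \om_{g,1}\rangle .
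\]
The form $y\,du-t\theta$ has zero period on the core of $N$, so it has a single-valued primitive on $N$. The right side is therefore an integral over $\pa N$, and it is bounded by Step 1. As $\om_{g,0}$ is single-valued in $t$, we conclude that
\[
\om_{g,0}=k_{2g-2}\,t^{2-2g}+O(1)
\]
for some constant $k_{2g-2}$.

Subtract $y_0(u)$ from $y$, and rescale $u$ and $y$ by $\sqrt t$. The curve and its Bergman kernel converge to a conic and its Bergman kernel. Hence $k_{2g-2}t^{2-2g}$ is the free energy $\om^G_{g,0}$ of the Gaussian curve
\[
y^2=u^2/4-t,\qquad\iota(u,y)=(-u,y),
\]
with the kernel $B^\ep$, $\ep=-1$.

\subsubsection*{Step 3: the Gaussian constants}
Let $\mu\in\{0,2\}$. Consider the probability measure on $\bR^k$ proportional to
\[
\prod_{i<j}(x_i^2-x_j^2)^2\,\prod_ix_i^\mu\,e^{-x_i^2/2\hbar},
\]
and put
\[
t=\Big(2k+\frac{\mu-1}2\Big)\hbar,\qquad\varrho(u)=\sum_i\frac{2u}{u^2-x_i^2}+\frac{\mu-1}{2u}-\frac u{2\hbar}.
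\]
We expand $\varrho$ at $u=\infty$. Integrate by parts along the vector field $\sum_i2x_i(u^2-x_i^2)^{-1}\pa_{x_i}$. This shows that the expectation of
\[
\Big(\varrho(u)^2-\frac1{4u^2}\Big)\prod_j\varrho(u_j)+\sum_j\Big(\frac1{(u-u_j)^2}-\frac1{(u+u_j)^2}\Big)\varrho(u)\prod_{l\neq j}\varrho(u_l)
\]
contains no negative powers of $u$, when expanded for $|u|\ll|u_j|$. These relations determine all moments recursively, as polynomials in $t$ and $\hbar^{\pm1}$.

On the Gaussian curve, the stable forms $\om^G_{g,n}$ and $y\,du$ are odd under $z\mapsto\bz$. The kernel satisfies
\[
B^\ep(z,z')+B^\ep(\bz,z')=\big((u-u')^{-2}+(u+u')^{-2}\big)\,du\,du'.
\]
With these identities, (T1) becomes the same system of relations. Hence the $n$-th cumulant of $\varrho\,du$ is $\sum_g\hbar^{2g-2+n}\om^G_{g,n}$ on the sheet $y\sim-u/2$, with $du\,du'/(u-u')^2$ subtracted when $n=2$.

The two ensembles are determinantal. They are built from the first $k$ even and the first $k$ odd Hermite functions, respectively. So their densities add up to the density of the Gaussian unitary ensemble of size $2k$. The correlators $\om^U_{g,n}$ of that ensemble are given by the ordinary recursion on the same curve, with $t=2k\hbar$. Thus
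\[
\sum_g\hbar^{2g}\om^U_{g,1}=\cosh(\hbar\pa_t/2)\sum_g\hbar^{2g}\om^G_{g,1}.
\]

Let $b$ be the path between the two points at infinity for which $\pa_t(y\,du)=\int_bB=\frac12\int_bB^\ep$. Integrate the terms of positive order in $\hbar$ over $b$. We have $\int_b\pa_t^2(y\,du)=1/t$. Put $\om^U_{0,0}=2\om^G_{0,0}=\frac12t^2\log t$, and define the genus one free energies by the variational formula. The proof of Lemma \ref{lem:var} applies to this curve, and gives
\[
\pa_t\sum_g\hbar^{2g-2}\om^U_{g,0}=2\cosh(\hbar\pa_t/2)\,\pa_t\sum_g\hbar^{2g-2}\om^G_{g,0}.
\]
Modulo polynomials in $t$, it is known \cite{IKT} that
\[
\sum_g\hbar^{2g-2}\om^U_{g,0}=\big(2\sinh(\hbar\pa_t/2)\big)^{-2}\log t .
\]
Dividing by $2\cosh(\hbar\pa_t/2)$ gives the stated constants. \qed

\section{Explicit Mirror Formulae}\label{sec:formulae}

\subsection{Local toric Fano surfaces}
Let $\si$ exchange the two coordinates of $\bZ^2$, and take $\gamma=(1,-1)$. Assumption \ref{as} holds for each polygon below, so Theorems \ref{thm:mirror} and \ref{thm:hae} apply to $K_S$.
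\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
$S$ & vertices of $P$ & real edges & punctures $o$\\ \hline\hline
$\bP^2$ & $(1,0),(0,1),(-1,-1)$ & 1 & 1\\ \hline
$\bP^1\times\bP^1$ & $\pm(1,0),\pm(0,1)$ & 0 & 2\\ \hline
$dP_1$ & $(1,0),(1,1),(0,1),(-1,-1)$ & 2 & 0\\ \hline
$dP_2$ & $\pm(1,0),\pm(0,1),(1,1)$ & 1 & 1\\ \hline
$dP_3$ & $\pm(1,0),\pm(0,1),\pm(1,1)$ & 2 & 0\\ \hline
\end{tabular}
\end{center}
The theorems also apply to the rotation by $\pi$ for $\bP^1\times\bP^1$ and $dP_3$. When $\ep=1$, the kernel $B^\ep$ is the pullback of the Bergman kernel of $C/\iota$.

\subsection{$K_{\bP^2}$}
The mirror map is $Q=q-6q^2+63q^3-\cdots$. Write $x_1=rs$ and $x_2=r/s$ on the real neck, so that
\[
r^2=-q/\big(1+r(s+s^{-1})\big).
\]
Lagrange inversion evaluates $\ell_0(\om_{0,1})$, and gives the disk potential
\[
G_{-1}=\sum_{k\text{ odd}}(-1)^{(k-1)/2}\,\frac{(3k-2)!!}{(k!!)^3}\,q^{k/2}=Q^{1/2}-\frac89\,Q^{3/2}+\cdots .
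\]

The space $\cM$ is affine, so $\cP$ has an algebraic section $(B',\eta')$. Let $\theta$ be a nowhere vanishing algebraic family of holomorphic forms. Define two series $\mathsf S$ and $\mathsf D$ by
\[
B^\ep=B'+\mathsf S\,\theta\theta,\qquad\eta=\eta'+\mathsf D\,\theta .
\]
Theorems \ref{thm:mirror} and \ref{thm:hae}(a) give the following finite generation result.

\begin{corollary}
For $K_{\bP^2}$ and every $\chi\geq1$,
\[
G_\chi\in\bC\big[q^{\pm1/2},(1+27q)^{-1}\big][\mathsf S,\mathsf D].
\]
\end{corollary}

We close with two checks of our conventions against \cite{KW1}. First, write
\[
G-\frac12\sum_g(-1)^{g-1}\hbar^{2g-2}F_g^X=\sum_{\chi,d}\ \sum_{k\text{ odd}}\frac{n^{(\chi)}_d}k\Big(2\sinh\frac{k\hbar}2\Big)^\chi Q^{kd/2}.
\]
For $d\leq4$, formula \eqref{eq:Z} gives the nonzero values
\[
n^{(-1)}_1=1,\qquad n^{(-1)}_3=-1,\qquad n^{(0)}_4=3,\qquad n^{(2)}_4=1 .
\]
Second, subtract the closed gap coefficient $B_{2g}/(2g(2g-2))$ from $2k_{2g-2}$, and pass to the coordinate $t_c=\sqrt3\,t$. For $g=2$ and $g=3$ this gives $-9/128$ and $81/512$. These integers and these coefficients are the ones found in \cite{KW1}.

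\end{document}
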